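\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Wt}{\mathfrak{W}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Lat}{\mathbb{L}at}
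\newcommand{\pH}{{}^{\mathrm p}\!H}

\begin{document}
\title[Varieties of $p$-adic Lattices]{The Cohen--Macaulay Property for Varieties of $p$-adic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14M15, 13A35, 20G25}
\keywords{Witt Vectors, Lattice Varieties, Schubert Varieties, Cohen--Macaulay Schemes}

\begin{abstract}
We prove that every Schubert variety in a Witt vector affine flag variety is Cohen--Macaulay as a perfect scheme, for every reductive group, parahoric level and prime. This includes all orbit closures in the varieties of special lattices. We then prove the conjecture of Cass and Louren\c{c}o on $\varphi$-rationality for lattices of rank two. We conclude by showing that Zhu's canonical finite type model of a Schubert variety for $\GL_4$ is not Cohen--Macaulay when $p$ is odd. Thus Zhu's conjecture on these models is false as stated, but becomes true after perfection.
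\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{H}, Haboush introduced varieties whose points are lattices over a ring of Witt vectors. Let $k=\overline{\mathbb F}_p$, let $\Wt(k)$ be its ring of Witt vectors, and let $K$ be a finite extension of $\Wt(k)[1/p]$ with ring of integers $\oo$ and uniformizer $\varpi$. Put $F=\oo^n$. Up to a homothety, the points of the lattice variety $\Lat^n_r(K)$ are the lattices of colength $nr$ in $F$. The main theorem of Haboush and Sano \cite{HS} asserts, for $\oo=\Wt(k)$, that this variety is normal and locally a complete intersection. It rests on the fact that the matrices whose columns span such a lattice form a complete intersection. Sano \cite{Sa} went on to study the closure of the second largest orbit.

Since then Zhu \cite{Z} and Bhatt and Scholze \cite{BS} have shown that varieties of lattices, and Schubert varieties for any reductive group over $K$, exist canonically as perfections of projective varieties. We work in their setting and use no result of \cite{H} or \cite{HS}. In this setting the complete intersection argument shows that $\Lat^n_r(K)$ is Cohen--Macaulay, meaning that its local cohomology vanishes below the top degree. Other orbit closures need not be local complete intersections in any finite type model (Remark \ref{R:lci}). The general question is whether they are Cohen--Macaulay.

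Over $k((t))$ this is settled by Frobenius splitting \cite{Fa,C}. In mixed characteristic the finite type models of the Demazure resolutions involve Frobenius twists, which obstruct that method. Zhu singled out a canonical model of each Schubert variety in the affine Grassmannian and conjectured that it is normal and Cohen--Macaulay \cite[Appendix B, Conjecture III]{Z}. Normality is known \cite{AGLR,CX}, and the conjecture was verified for Schubert varieties in minuscule admissible loci in \cite{AGLR,CL}. Cass and Louren\c{c}o \cite{CL} conjectured that all perfect Schubert varieties are $\varphi$-rational, that is, Cohen--Macaulay with Frobenius-simple top local cohomology. They proved this, in a stronger form, when the parahoric group acts through its reduction modulo $p$. For a given simply connected group this covers finitely many Schubert varieties.

We prove three results. The Main Theorem, in Section \ref{S:main}, is that all perfect Schubert varieties are Cohen--Macaulay, with no condition on the group, the parahoric subgroup or $p$. Kodaira vanishing follows. In Section \ref{S:two} we prove the whole Cass--Louren\c{c}o conjecture for $\GL_2$, and hence for every $\Lat^2_r(K)$. In Section \ref{S:can} we disprove Zhu's conjecture for every odd $p$: the canonical model of a seven-dimensional variety of lattices of rank four is not Cohen--Macaulay. We do not prove the simplicity assertion of the Cass--Louren\c{c}o conjecture in higher rank.

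Our tool, developed in Section \ref{S:op}, is a mod $p$ version of the familiar intertwining functors on flag varieties (see \cite{BBM}). They are exact by the strong Artin vanishing theorem of Bhatt, Blickle, Lyubeznik, Singh and Zhang \cite{BBLSZ}. Unlike their $\ell$-adic counterparts they annihilate many sheaves, and we exploit this. The last step of the proof moves the bad locus by minimal parabolic subgroups. That idea is due to Brion \cite{Br} for finite flag varieties, where Larson \cite{La} has recently applied it to $F$-rationality.

\section{Lattice Varieties and Schubert Varieties}\label{S:lv}

A \emph{perfect variety} is the perfection of a separated $k$-scheme of finite type, which is called a \emph{model} of it. Frobenius is denoted by $\varphi$. Until Section \ref{S:can}, schemes other than models are perfect. For a perfect $k$-algebra $R$ put $\oo(R)=\Wt(R)\otimes_{\Wt(k)}\oo$. Its elements are uniquely of the form $\sum[x_i]\varpi^i$, and we call $x_i$ the coefficient of $\varpi^i$.

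We recall some facts from \cite[\S1]{Z}, \cite{BS} and \cite[\S3]{AGLR}. The Schubert varieties of a connected reductive $K$-group are isomorphic to those of the simply connected cover of its derived group, so we let $G$ be semisimple and simply connected. Let $LG$ be its loop group, $B$ an Iwahori subgroup, $\Fl=LG/B$, and $(W,S)$ the affine Weyl group, with length function $\ell$. We call a pair $(y,z)$ in $W$ \emph{additive} if $\ell(yz)=\ell(y)+\ell(z)$.

\begin{itemize}
\item[(F1)] The $B$-orbits $O_w$ in $\Fl$ are affine spaces of dimension $\ell(w)$. The closure $X_w=\bigcup_{v\le w}O_v$ is a projective perfect variety.
\item[(F2)] Let $O(z)\subset\Fl\times\Fl$ be the space of pairs in relative position $z$. Its projections $q_1,q_2$ to $\Fl$ are \'etale locally trivial with fiber $\mathbb A^{\ell(z)}$. If $(y,z)$ is additive, then $O(y)\times_{\Fl}O(z)\simeq O(yz)$. Otherwise this fiber product maps into the union of the $O(x)$ with $\ell(x)<\ell(y)+\ell(z)$.
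\item[(F3)] If $I\subset S$ generates a finite group, the projection $\pi_I:\Fl\to\Fl_I$ to the partial affine flag variety is \'etale locally trivial, with fiber the perfection of a flag variety. For $I=\{s\}$ the fiber is $\pr^1$. The Schubert varieties in $\Fl_I$ are the $B$-orbit closures, and the inverse image of each is some $X_w$.
\end{itemize}

A lattice $L\subset F$ has \emph{type} $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ if $F/L\simeq\bigoplus\oo/\varpi^{\lambda_i}$. The closure $X(\lambda)$ of the set of lattices of type $\lambda$ is a Schubert variety for $\SL_n$, and $\Lat^n_r(K)=X(nr,0,\dots,0)$.

For $h\ge\lambda_1$ let $\GG$ be the smooth connected $k$-group $R\mapsto\GL_n(\Wt_h(R)\otimes_{\Wt(k)}\oo)$. Its quotient by the reduced stabilizer of a lattice of type $\lambda$ is a model of the open orbit in $X(\lambda)$. Zhu's \emph{canonical model} $X(\lambda)'$ is the normal model of $X(\lambda)$ having the same function field as this quotient \cite[\S B.2]{Z}, \cite[Theorem 2.9]{CX}. A rational map from a normal variety is a morphism as soon as its perfection is one. In particular $\GG$ acts on $X(\lambda)'$.

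\begin{definition}[\cite{CL}]
A perfect variety is \emph{Cohen--Macaulay} if each of its local rings $(R,\fm)$ has $H^i_\fm(R)=0$ for $i<\dim R$. It is \emph{$\varphi$-rational} if moreover $H^{\dim R}_\fm(R)$ is always a simple $R[\varphi]$-module.
\end{definition}

The first condition says that Frobenius is nilpotent on the lower local cohomology of one, and hence every, model. By local duality it says that the Frobenius trace is nilpotent on the corresponding cohomology sheaves of the dualizing complex of the model \cite[\S2]{CL}. On an irreducible perfect variety the points where it fails therefore form a closed set.

\begin{lemma}\label{L:inv}
$X_w$ is Cohen--Macaulay if and only if $X_{w^{-1}}$ is.
\end{lemma}

\begin{proof}
The locus where the condition fails is closed and $B$-stable. So it suffices to compare the local rings $R_1$ and $R_2$ at the generic points of $O_v\subset X_w$ and $O_{v^{-1}}\subset X_{w^{-1}}$. Both have dimension $\ell(w)-\ell(v)$. The maps $g\mapsto gB$ and $g\mapsto g^{-1}B$ make the scheme $\overline{BwB}$ a $B$-torsor over $X_w$ and over $X_{w^{-1}}$. Its local ring $R$ at the generic point of $BvB$ is thus faithfully flat over each $R_j$, and the maximal ideal of $R_j$ generates that of $R$ up to radical. By flat base change, $H^i_\fm(R_j)$ vanishes exactly when $H^i_\fm(R)$ does.
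\end{proof}

\section{Exact Operators on Perverse Sheaves}\label{S:op}

This section prepares the proof of the Main Theorem. A \emph{complex} is a bounded constructible complex of \'etale $\Fp$-sheaves, and all functors are derived. The support of a complex is the closure of the set where its stalks are nonzero. Complexes on $\Fl$ are supported on finitely many cells.

We use Gabber's perverse t-structure \cite{Ga,C}, which is \'etale local and is unchanged by perfection. Perverse sheaves have finite length, direct image along a closed immersion is t-exact, and $\Fp[\dim X]$ lies in perverse degrees $\le0$. We need the following further results.

\begin{itemize}
\item[(P1)] A connected perfect variety $X$ is Cohen--Macaulay if and only if $\Fp[\dim X]$ is perverse. It is $\varphi$-rational if and only if $\Fp[\dim X]$ is perverse and simple \cite[Theorem 1.1]{CL}; see also \cite{BBLSZ}.
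\item[(P2)] If $f$ is smooth of relative dimension $d$, then $f^*[d]$ is t-exact. If $f$ is affine, then $f_!$ is t-exact \cite[Lemma 5.2, Theorem 5.3]{BBLSZ}.
\item[(P3)] Subquotients of a perverse sheaf which is equivariant for a smooth connected group are equivariant \cite[\S3]{C}.
\end{itemize}

\begin{definition}
Let $C_w$ be the complex $\Fp[\ell(w)]$ on $X_w$, regarded on $\Fl$. For a complex $P$ on $\Fl$ and $z\in W$, put
\[
P\star z=q_{2!}\,q_1^*P[\ell(z)],
\]
where $q_1$ and $q_2$ are the projections of $O(z)$.
\end{definition}

\begin{lemma}\label{L:op}
The functor $P\mapsto P\star z$ is t-exact, and $(P\star y)\star z\simeq P\star yz$ when $(y,z)$ is additive. Let $s\in S$. If $us<u$, then $C_u\star s=0$. If $us>u$, there is a distinguished triangle
\begin{equation}\label{E:tri}
C_u\longrightarrow C_u\star s\longrightarrow C_{us}\longrightarrow C_u[1].
\end{equation}
\end{lemma}

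\begin{proof}
The first sentence follows from (F2), (P2) and proper base change. Since $O(s)$ is the complement of the diagonal in $\Fl\times_{\Fl_s}\Fl$, there is a functorial triangle
\begin{equation}\label{E:fun}
P\longrightarrow P\star s\longrightarrow\pi_s^*\pi_{s*}P[1]\longrightarrow P[1].
\end{equation}
By the Artin--Schreier sequence, $R\Gamma(\pr^1,\Fp)=\Fp$. Every fiber of $X_u\to\pi_s(X_u)$ is a point or a whole $\pr^1$. Hence $\pi_s^*\pi_{s*}$ carries the constant sheaf on $X_u$ to the constant sheaf on $\pi_s^{-1}\pi_s(X_u)$. This variety is $X_u$ if $us<u$ and $X_{us}$ if $us>u$.
\end{proof}

The group $W$ acts on a real affine space and permutes its alcoves simply transitively. Let $A$ be the alcove of $B$. By an affine root we mean an affine function whose zero set is a wall. The number $\ell(yz)$ counts the walls between $y^{-1}A$ and $zA$. Therefore $(y,z)$ fails to be additive exactly when some affine root is positive on $A$ and negative on both $y^{-1}A$ and $zA$.

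\begin{lemma}\label{L:zero}
If $(u,z)$ is not additive, then $C_u\star z=0$.
\end{lemma}

\begin{proof}
We use induction on $\ell(u)$, which is positive. Write $u=ys$ with $s\in S$ and $y<u$. If $sz<z$, then $C_u\star z=(C_u\star s)\star sz=0$. Suppose that $sz>z$. From \eqref{E:tri} we obtain a triangle with terms $C_y\star z$, $C_y\star sz$ and $C_u\star z$. The pair $(y,sz)$ is not additive, so it is enough to show that $(y,z)$ is not additive either.

Choose an affine root $a$ which is positive on $A$ and negative on $y^{-1}A$ and $szA$. Let $\alpha$ be the simple affine root of $s$. It is positive on $A$, $y^{-1}A$ and $zA$. In particular $a$ and $\alpha$ have different walls, so that $a'=a\circ s$ is positive on $A$. It is negative on $zA$. Write $a'=a+m\alpha$ with $m$ real. If $m\ge0$, then $a=a'-m\alpha$ is negative on $zA$. If $m<0$, then $a'$ is negative on $y^{-1}A$. In both cases $(y,z)$ is not additive.
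\end{proof}

\begin{lemma}\label{L:nonzero}
Suppose that $P$ is supported on the cells of dimension at most $\ell(v)$ and that $X_v\subset\supp P$. If $(v,z)$ is additive, then $X_{vz}\subset\supp(P\star z)$.
\end{lemma}

\begin{proof}
Let $x'\in O_{vz}$, and let $(x,x')\in O(z)$ with $x$ in a cell of dimension at most $\ell(v)$. By (F2), $x$ lies in $O_v$ and is determined by $x'$. Thus the restriction of $P\star z$ to $O_{vz}$ is a shift of the pullback of $P|_{O_v}$ along an affine space bundle $O_{vz}\to O_v$.
\end{proof}

Fix a special vertex $0$ of $A$, so that every wall is parallel to a wall through $0$. Let $J\subset S$ consist of the simple reflections fixing $0$. The next lemma uses that $W$ is affine.

\begin{lemma}\label{L:alc}
Let $v\in W$.
\begin{enumerate}
\item For each $w\in W$ there is $z$ such that $(v,z)$ is additive and $wzt<wz$ for all $t\in J$.
\item Suppose that $tu<u$ for all $t\in J$, and that some $s\in S$ satisfies $us>u$ and $vs<v$. Then there is $z$ such that $(v,z)$ is additive and $(u,z)$ is not.
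\end{enumerate}
\end{lemma}

\begin{proof}
Choose $x\in A$ and $y\in v^{-1}A$ so that $x-y$ is parallel to no wall. Let $\fc$ be the open Weyl chamber of vectors which contains $x-y$. For $x'\in x+\fc$, every affine root is strictly monotone on the sequence $y,x,x'$. Consequently $(v,z)$ is additive whenever $zA$ meets $x+\fc$.

(1) Fix $y'\in w^{-1}A$. The orbit $W\cdot0$ is a lattice, so it contains a point $\nu$ of $(x+\fc)\cap(y'+\fc)$. Let $zA$ be the alcove in $\nu+\fc$ having $\nu$ as a vertex. Then $z(0)=\nu$ and $(v,z)$ is additive. For $t\in J$ the wall between $zA$ and $ztA$ passes through $\nu$. It therefore separates $zA$ from $y'\in\nu-\fc$, which means that $wzt<wz$.

(2) Let $\alpha$ be the simple affine root of $s$. By the hypothesis on $u$, all walls through $0$ separate $A$ from $uA$. So all walls through the special vertex $u^{-1}(0)$ separate $u^{-1}A$ from $A$, and one of them has the form $\{\alpha=b\}$. Since $\alpha$ is positive on both alcoves, $b>0$. Since $A$ touches $\{\alpha=0\}$, we have $\alpha<b$ on $A$ and $\alpha>b$ on $u^{-1}A$. On the other hand $vs<v$ gives $\alpha(y)<0<\alpha(x)$, so $\alpha$ is unbounded above on $x+\fc$. Take for $zA$ an alcove meeting $x+\fc$ on which $\alpha>b$. The affine root $b-\alpha$ shows that $(u,z)$ is not additive.
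\end{proof}

\section{The Main Theorem}\label{S:main}

We first treat the Schubert varieties which are stable under a special parahoric subgroup, and then reduce the general case to them. Put
\[
E_w=\bigoplus_{i<0}\pH^i(C_w).
\]
By (P1), $X_w$ is Cohen--Macaulay exactly when $E_w=0$. The support of $E_w$ is stable under $B(k)$, so it is a union of Schubert varieties. If $ws<w$, then $C_w$ is a pullback along $\pi_s$, and by (P2) the support of $E_w$ is a union of fibers of $\pi_s$.

\begin{proposition}\label{P:sp}
If $tw<w$ for all $t\in J$, then $X_w$ is Cohen--Macaulay.
\end{proposition}

\begin{proof}
Write $w=w_Jy$, where $w_J$ is the longest element of $W_J$ and $y$ is the shortest element of $W_Jw$. We use induction on $\ell(y)$. If $y=1$, then $X_w$ is the perfection of a flag variety. Otherwise choose $s\in S$ with $ys<y$ and put $u=ws$. Then $ys$ is shortest in its coset, so $u<w$ and $tu<u$ for all $t\in J$. By induction $C_u$ is perverse, and hence so is $C_u\star s$. The triangle \eqref{E:tri} now shows that
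\[
E_w=\ker(C_u\to C_u\star s).
\]

Suppose that $E_w\ne0$, and choose $v$ of maximal length with $X_v\subset\supp E_w$. This support is a union of fibers of $\pi_s$, so $vs<v$. Take $z$ as in Lemma \ref{L:alc}(2). Then $E_w\star z\neq0$ by Lemma \ref{L:nonzero}. But by exactness $E_w\star z$ is a subobject of $C_u\star z$, which is zero by Lemma \ref{L:zero}.
\end{proof}

\begin{theorem}[\textbf{Main Theorem}]\label{T:main}
For every connected reductive group over $K$ and every parahoric subgroup, all Schubert varieties in the associated Witt vector affine flag variety are normal and Cohen--Macaulay. In particular this holds for all the varieties $X(\lambda)$ and all Iwahori orbit closures in them.
\end{theorem}

\begin{proof}
Normality is \cite[Lemma 2.8]{CX}. By (F3), (P1) and (P2) it remains to show that $E_w=0$ for all $w$. Call $(v,w)$ \emph{bad} if $X_v\subset\supp E_w$, and suppose that bad pairs exist. Call a bad pair \emph{extremal} if $\ell(w)-\ell(v)$ is least among all bad pairs. For an extremal pair, $E_w$ is supported on cells of dimension at most $\ell(v)$.

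We claim that if $(v,w)$ is extremal and $vs>v$, then $(vs,ws)$ is extremal. If $ws<w$, then $(vs,w)$ would be bad, contrary to extremality. So $ws>w$, and \eqref{E:tri} together with t-exactness gives an exact sequence
\[
E_w\longrightarrow E_w\star s\longrightarrow E_{ws}.
\]
The generic point of $X_{vs}$ is outside the support of the first term. By Lemma \ref{L:nonzero} it is in the support of the second. So it is in the support of the third, which proves the claim.

Fix an extremal pair $(v,w)$ and take $z$ as in Lemma \ref{L:alc}(1). Applying the claim along a reduced word for $z$, we find that $(vz,wz)$ is bad. But Proposition \ref{P:sp} applies to $(wz)^{-1}$, so $X_{wz}$ is Cohen--Macaulay by Lemma \ref{L:inv}. This is a contradiction.
\end{proof}

\begin{corollary}
\leavevmode
\begin{enumerate}
\item If $X$ is a Schubert variety and $\mathcal L$ is an ample line bundle on it, then $H^i(X,\mathcal L^{-1})=0$ for $i<\dim X$.
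\item For $w\ne1$ the boundary $\partial X_w=X_w\setminus O_w$ is Cohen--Macaulay.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Choose a projective model $(X_0,\mathcal L_0)$. The group in question is the direct limit of the $H^i(X_0,\mathcal L_0^{-p^e})$ along Frobenius. For large $e$, duality and Serre vanishing identify the dual of this group with $H^0(X_0,\mathcal H^{-i}(\omega^\bullet_{X_0})\otimes\mathcal L_0^{p^e})$. The dual transition maps are induced by the Frobenius trace, which is nilpotent for $i<\dim X$ by the theorem.

(2) The complex $C_1\star w$ is the extension by zero of $\Fp[\ell(w)]$ from $O_w$. It is perverse, and so is $C_w$. The fiber of $C_1\star w\to C_w$ therefore lies in perverse degrees $\geq 0$. This fiber is $\Fp[\ell(w)-1]$ on $\partial X_w$, so (P1) applies.
\end{proof}

\begin{remark}\label{R:lci}
One cannot ask for local complete intersections in the Main Theorem. Consider the fourfold $X(2,1,0)\subset\Lat^3_1(K)$. The chains $L\subset L'\subset F$ with $F/L'\simeq k^2$ and $L'/L\simeq k$ form a $\pr^2$-bundle over $\pr^2$ which resolves it. The only nontrivial fiber is a $\pr^2$ over the point $\varpi F$, and it has codimension two. So an ample line bundle on the resolution has infinite order on the punctured local scheme at $\varpi F$. The punctured spectrum of a complete intersection of dimension at least four has trivial Picard group \cite[XI, 3.13]{SGA2}. Hence no model of $X(2,1,0)$ is locally a complete intersection.
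\end{remark}

\section{Lattices of Rank Two}\label{S:two}

In this section $n=2$, and $Q_N=X(N,0)$ is the $N$-dimensional variety of all lattices of colength $N$ in $F$. Every $X_w$ for $\SL_2$ with $w\neq 1$ is a $\pr^1$-bundle over some $Q_N$. We show that a failure of $\varphi$-rationality would persist as $N$ tends to infinity, and we then exclude it in the limit. Cohomology has coefficients in $\Fp$ unless otherwise indicated.

Call a proper scheme \emph{acyclic} if its cohomology is that of a point. For $us>u$, both $X_u$ and $X_{us}$ map onto $\pi_s(X_u)$ with acyclic fibers. By induction all Schubert varieties are acyclic. In the tree of $\SL_2$, the points of $Q_N$ are the vertices of a ball of radius $N$ whose distance from the center has the parity of $N$. The lattices of a given colength between two given lattices form the intersection of two such sets. When nonempty, this is again such a set. Hence they form an acyclic variety.

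Fix $m\ge1$. For $N\ge2m$ let $Z_N\subset Q_N$ consist of the lattices contained in $\varpi^mF$. It is isomorphic to $Q_{N-2m}$ and has codimension $2m$. For $N\ge M\ge2m$ let
\[
T_{M,N}=\{(L,L')\in Q_M\times Q_N:\ L'\subset L\},
\]
with projections $q$ to $Q_M$ and $\rho$ to $Q_N$. Then $q^{-1}Z_M\subset\rho^{-1}Z_N$, and $\rho$ is proper with acyclic fibers. So for $\eta\in H^{2m}_{Z_M}(Q_M)$ there is a unique $\eta_N\in H^{2m}_{Z_N}(Q_N)$ such that
\begin{equation}\label{E:tr}
\rho^*\eta_N=q^*\eta\quad\text{in }H^{2m}_{\rho^{-1}Z_N}(T_{M,N}).
\end{equation}
This construction is transitive in $N$, as one sees by pulling back to the variety of chains $L\supset L'\supset L''$.

\begin{lemma}\label{L:pers}
Suppose that $Q_M$ is not $\varphi$-rational. Then there are $m\ge1$ and $\eta\in H^{2m}_{Z_M}(Q_M)$ such that, for all $N\ge M$, the class $\eta_N$ is nonzero at the generic point of $Z_N$.
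\end{lemma}

\begin{proof}
By the Main Theorem the shifted constant sheaf of a Schubert variety is perverse. For degree reasons it has no nonzero quotient with smaller support, so it surjects onto the intersection complex. For $Q_M$ the kernel is nonzero by (P1). Choose a simple subobject of the kernel. It is equivariant, by (P3) applied to the canonical model. Stabilizers of lattices are connected, so it is the intersection complex of $Z_M$ with constant coefficients, for some $m\ge1$. We obtain a morphism
\[
\eta:\mathbb F_{p,Z_M}[M-2m]\longrightarrow\mathbb F_{p,Q_M}[M]
\]
which is nonzero at the generic point of $Z_M$. Such a morphism is a class in $H^{2m}_{Z_M}(Q_M)$.

By transitivity it suffices to show that generic nonvanishing passes from $M$ to $N=M+1$. Write $S=\{s,t\}$. With suitable labeling, $T_{M,M+1}=X_u$ and $q^{-1}Z_M=X_v$, where $ut<u$ and $vt<v$, and the projections are $q=\pi_t$ and $\rho=\pi_s$. Apply \eqref{E:fun} to $q^*\eta:C_v\to C_u$. By the Main Theorem this gives a morphism between the short exact sequences
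\[
0\to C_v\to C_v\star s\to C_{vs}\to0,\qquad
0\to C_u\to C_u\star s\to C_{us}\to0,
\]
whose last component is $\pi_s^*\eta_N$. Let $P\subset C_u$ be the image of $C_v$, and put $P'=(P\star s)\cap C_u$. The image of $\pi_s^*\eta_N$ is $(P\star s)/P'$. By Lemma \ref{L:nonzero}, $P\star s$ has support $X_{vs}$. On the other hand $P'\star t\subset C_u\star t=0$, and $(vs,t)$ is additive because $W$ is infinite dihedral. By the same lemma $P'$ vanishes at the generic point of $X_{vs}$. So $(P\star s)/P'$ does not vanish there.
\end{proof}

Let $Y$ be the perfect affine scheme whose $R$-points are the tuples
\[
(\xi_1,\dots,\xi_{2m},b,c)\in\oo(R)^{2m+2}
\]
for which the coefficient of $\varpi$ in each $\xi_i$, and the coefficients of $\varpi^m$ in $b$ and $c$, are units. Put
\[
g=\begin{pmatrix}\xi_1\cdots\xi_m&b\\ c&\xi_{m+1}\cdots\xi_{2m}\end{pmatrix}.
\]
Let $Y_N\subset Y$ be the closed subscheme where $\varpi^N$ divides $\det g$, and put $Y_\infty=\bigcap Y_N$. In any scheme over $Y$, write $Z$ for the locus where $g\equiv0\pmod{\varpi^m}$. It is defined by finitely many equations. The proof of the next lemma is suggested by the description of arc spaces of toric varieties in terms of divisors in \cite{BNS}.

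\begin{lemma}\label{L:lim}
$H^i_Z(Y_\infty)=0$ for $i\le2m$.
\end{lemma}

\begin{proof}
A map of quasi-compact quasi-separated schemes is an arc-cover if every point of the target with values in a valuation ring of rank at most one lifts after an extension of valuation rings. \'Etale cohomology with torsion coefficients satisfies descent for such covers \cite{BM}. So we may form relative groups $H^i_Z(U,U')$ for arc-subsheaves $U'\subset U$ of $Y_\infty$. They have the long exact sequence of a triple, and
\[
H_Z^i(U\cup U',U')=H_Z^i(U,U\cap U').
\]
By a \emph{test point} we mean a map $\Spec V\to Y_\infty$ sending the closed point into $Z$, where $V$ is a complete valuation ring of rank at most one with algebraically closed fraction field. Suppose that $U'\subset U$ are finite unions of subfunctors represented by affine schemes, and that they have the same test points. Then $U=U'\cup(U\setminus Z)$ as arc-sheaves, and so $H^*_Z(U,U')=0$.

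For an $m$-element subset $I$ of $\{1,\dots,2m\}$, let $U_I\subset Y_\infty$ be the subfunctor on which $b$ is a unit multiple of $\prod_{i\in I}\xi_i$. For a partition $\Pi$ of $\{1,\dots,2m\}$ into $r$ blocks, let $U_{I,\Pi}\subset U_I$ be the subfunctor on which the $\xi_i$ in each block are unit multiples of one another. The $\xi_i$ are not zero divisors. So a point of $U_{I,\Pi}$ is given uniquely by one $\xi_i$ from each block together with a list of units. This identifies $U_{I,\Pi}$ with an affine open neighborhood of $Z=\{0\}\times\Omega$ in $\mathbb A^r\times\Omega$. Here $\Omega$ is affine, and $\mathbb A^r$ records the constant coefficients of the chosen $\xi_i$.

The coherent local cohomology along $Z$ is therefore concentrated in degree $r$. For the grading given by $\mathbb A^r$, it is a direct sum of pieces of strictly negative degree. Frobenius multiplies degrees by $p$, so it fixes no nonzero element. The Artin--Schreier sequence gives $H^i_Z(U_{I,\Pi})=0$ for $i\le r$.

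Let $\Gamma$ be a simple graph whose vertices are the blocks of $\Pi$. For an edge $e$, let $\Pi/e$ be obtained by merging its ends, and put $D_\Gamma=\bigcup_eU_{I,\Pi/e}$. We claim that
\begin{equation}\label{E:graph}
H^i_Z(U_{I,\Pi},D_\Gamma)=0\qquad(i\le r).
\end{equation}
We have just proved this for graphs without edges. If $e$ is an edge, then $U_{I,\Pi/e}\cap D_{\Gamma-e}=D_{\Gamma/e}$, where $\Gamma-e$ and $\Gamma/e$ are the simple graphs obtained by deleting and by contracting $e$. So there is an exact sequence
\[
H^{i-1}_Z(U_{I,\Pi/e},D_{\Gamma/e})\to H^i_Z(U_{I,\Pi},D_\Gamma)\to H^i_Z(U_{I,\Pi},D_{\Gamma-e}),
\]
and \eqref{E:graph} follows by induction on the number of edges.

At a test point each $\xi_i$ has the form $[a]+\varpi\cdot(\text{unit})$, with $a$ in the maximal ideal of $V$. Such an element is prime in the domain $\oo(V)$. Indeed the quotient is $V$ if $a=0$, and otherwise it is the valuation ring of an untilt \cite[\S2.2]{FF}. Since $bc=\xi_1\cdots\xi_{2m}$, the element $b$ is a unit times a product of some of the $\xi_i$. Reducing to the residue field shows that there are $m$ factors. So every test point lies in some $U_I$.

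Order the sets $I$ totally so that the sum of the elements is nondecreasing, and let $U_{<I}$ be the union of the $U_{I'}$ with $I'$ preceding $I$. Let $\Gamma_I$ be the graph on $\{1,\dots,2m\}$ joining $i$ to $j$ when $i<j$, $i\notin I$ and $j\in I$. Exchanging $j$ for $i$ shows that $D_{\Gamma_I}\subset U_I\cap U_{<I}$.

These two subsheaves have the same test points. To see this, consider a test point of $U_I\cap U_{I'}$ with $I'\ne I$. By primality, $I$ and $I'$ meet each class of associated $\xi_i$ in the same number of indices. If the point is not in $D_{\Gamma_I}$, then $I$ meets each class in an initial segment, and so $I'$ has a larger sum than $I$. Consequently
\[
H^i_Z(U_I\cup U_{<I},U_{<I})=H^i_Z(U_I,D_{\Gamma_I})=0\qquad(i\le2m).
\]
Adjoining the $U_I$ one at a time proves the lemma.
\end{proof}

\begin{theorem}
Every $Q_N$ is $\varphi$-rational. Hence so is every Schubert variety for $\SL_2$ or $\GL_2$, and in particular every $\Lat^2_r(K)$.
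\end{theorem}

\begin{proof}
Suppose that $Q_M$ is not, and take $m$ and $\eta$ from Lemma \ref{L:pers}. Let $T\subset Q_M\times Y_M$ be the closed subscheme where $gF\subset L$. A geometric fiber of $T\to Y_M$ consists of the lattices of colength $M$ between $gF+\varpi^MF$ and $F$, so it is acyclic. The rule \eqref{E:tr} thus produces a class $\theta\in H^{2m}_Z(Y_M)$. For $N\ge M$, its restriction to $Y_N\setminus Y_{N+1}$ is $f_N^*\eta_N$, where
\[
f_N:Y_N\setminus Y_{N+1}\longrightarrow Q_N
\]
sends a tuple to the lattice $gF$. By Lemma \ref{L:lim}, $\theta$ vanishes on $Y_\infty$. \'Etale cohomology commutes with the limit $Y_\infty=\varprojlim Y_N$, so $f_N^*\eta_N=0$ for large $N$. We show that this is impossible when $N>2m$.

First, $f_N$ is flat. For $h>m$ consider the multiplication map $(\oo/\varpi^h)^m\to\oo/\varpi^h$ on the open set where all factors have valuation at most one. This set is a finite union of orbits of the unit group. The orbit with valuations $(j_i)$ has codimension $\sum j_i$, and it maps equivariantly onto an orbit of the same codimension. So all nonempty fibers have dimension $(m-1)h$, and the map is flat on smooth models. Passing to perfections and to the limit over $h$, we find that $g$ is a flat map from $Y$ to the scheme of $2\times2$ matrices. The map $f_N$ is a base change of this one followed by the projection of a torsor.

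Next, the tuple with $\xi_i=\varpi$, $b=\varpi^m$ and $c=\varpi^m+\varpi^{N-m}$ maps into $Z_N$. By flatness the generic point $\zeta$ of $Z_N$ is the image of some point $y$. Let $R$ and $R'$ be the local rings at $\zeta$ and $y$. The Main Theorem gives $H^{2m-1}_\fm(R)=0$. By the Artin--Schreier sequence, the nonzero germ of $\eta_N$ at $\zeta$ therefore has nonzero image in $H^{2m}_\fm(R)$. By faithful flatness it has nonzero image in $H^{2m}_\fm(R)\otimes_RR'=H^{2m}_Z(R')$. Hence $f_N^*\eta_N\ne0$.
\end{proof}

\section{Canonical Models and the Classical Case}\label{S:can}

Over $k((t))$ the usual finite type Schubert varieties for $\GL_n$ are Cohen--Macaulay \cite{Fa}. We show that their counterparts in mixed characteristic need not be. The reason is that a variety of unseparated flags in the sense of Haboush and Lauritzen \cite{HL} occurs as an exceptional divisor. Such varieties are a known source of failures of vanishing theorems \cite{LR}. In this section $\oo=\Wt(k)$, and schemes are no longer assumed perfect.

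Let $X=X(2,1,0,0)$, let $X'$ be its canonical model, and put $V=F/pF=k^4$. The variety $X$ has dimension $7$. The complement $Z$ of its open orbit consists of the lattices containing $pF$ and has dimension $3$. Let $\mathcal B$ be the variety of flags $V_2\subset V_3\subset V$, and put $\OO(1)=\det V_2^\vee$. We regard $\varphi^*V_2$ as a subbundle of the trivial bundle of rank four.

\begin{lemma}\label{L:res}
There is a proper birational map $f:\widetilde X\to X'$ from a smooth variety which is an isomorphism over the open orbit. Its exceptional locus is the divisor
\[
D=\{(\Lambda,V_2,V_3):\ \Lambda\text{ a line in }\varphi^*V_2\},
\]
whose conormal bundle is $\mathcal N=(V/V_3)^{\otimes p}\otimes\OO(p)\otimes\Lambda$. On topological spaces, $D\to Z$ is the map $D\to\pr^3$ given by $\Lambda$.
\end{lemma}

\begin{proof}
For a flag in $\mathcal B$ let $L_i\subset F$ be the inverse image of $V_i$. Then $L_2/pL_3$ is a vector space of dimension three, and its planes correspond to certain lattices $L$ in $X$. A lattice of type $(2,1,0,0)$ arises from exactly one flag. The lattice $L$ lies in $Z$ exactly when the plane contains the line $pF/pL_3$.

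Let $\GG=\GL_4(\Wt_2(-))$, and let $H\subset\GG$ be the stabilizer of the standard flag. It is smooth and $\GG/H=\mathcal B$. Write the entries of an element of $H$ as Witt vectors $(a_{ij},a'_{ij})$. This element acts on $L_2/pL_3$, in the basis $e_1,e_2,pe_4$, by a matrix whose entrywise $p$-th power is
\[
\begin{pmatrix}a_{11}^p&a_{12}^p&0\\ a_{21}^p&a_{22}^p&0\\ a'_{41}&a'_{42}&a_{44}^p\end{pmatrix}.
\]
This is an algebraic representation of $H$. It defines a homogeneous bundle $\mathcal E$ on $\mathcal B$ and an exact sequence
\[
0\to(V/V_3)^{\otimes p}\to\mathcal E\to\varphi^*V_2\to0.
\]
Let $\widetilde X$ be the bundle of planes in $\mathcal E$. Its perfection parametrizes the triples $(V_2,V_3,L)$ above. Since $a'_{41}$ and $a'_{42}$ occur linearly, the $\GG$-orbit map of the plane $\langle e_1,e_2\rangle$ is smooth. So the open orbit in $\widetilde X$ is the quotient of $\GG$ by a reduced stabilizer, and it coincides with the open orbit in $X'$. As $\widetilde X$ is normal, this identification extends to $f$.

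The divisor $D$ is the zero scheme of the map from $(V/V_3)^{\otimes p}$ to the tautological quotient line bundle of $\mathcal E$. On $D$ that quotient is $\varphi^*V_2/\Lambda\simeq\OO(-p)\otimes\Lambda^{-1}$, which gives the formula for $\mathcal N$.
\end{proof}

Let $D_\kappa$ be the generic fiber of $D\to\pr^3$, where $\kappa=k(\pr^3)$. It is an integral projective threefold over $\kappa$, and $\mathcal N$ is ample on it.

\begin{lemma}\label{L:coh}
We have $H^2(D_\kappa,\mathcal N^j)=0$ for $j\ge1$. If $p$ is odd, then $H^1(D_\kappa,\OO)\ne0$.
\end{lemma}

\begin{proof}
Put $\mathcal Q=V/V_2$. Let $\Phi\subset\operatorname{Gr}(2,4)_\kappa$ be the zero scheme of the section of $\varphi^*\mathcal Q$ given by the generic line $\Lambda$. Then $D_\kappa$ is the bundle of line quotients of $\mathcal Q$ over $\Phi$. So $\Phi$ is an integral surface, and for $j\geq 0$
\[
H^i(D_\kappa,\mathcal N^j)=H^i(\Phi,\Sym^{pj}\mathcal Q\otimes\OO(pj)).
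\]
By adjunction $\omega_\Phi=\OO(p-4)$, so duality gives $H^2(\Phi,\OO(pj))=0$ for $j\ge1$. The bundle $\Sym^{pj}\mathcal Q$ is globally generated, and $H^2$ is right exact on $\Phi$. This proves the first assertion.

For the second put $\mathcal S=V_2^\vee$, and consider the following exact sequences on the Grassmannian. The first is the Koszul resolution of $\OO_\Phi$.
\begin{gather*}
0\to\OO(-p)\to\varphi^*\mathcal Q^\vee\to\OO\to\OO_\Phi\to0,\\
0\to\varphi^*\mathcal Q^\vee\to\OO^{\oplus4}\to\varphi^*\mathcal S\to0,\\
0\to\varphi^*\mathcal S\to\Sym^p\mathcal S\to\Sym^{p-2}\mathcal S\otimes\det\mathcal S\to0.
\end{gather*}
The Grassmannian is a four-dimensional quadric, so its line bundles have no intermediate cohomology. The first two sequences then give
\[
H^1(\Phi,\OO)\simeq H^2(\varphi^*\mathcal Q^\vee)\simeq H^1(\varphi^*\mathcal S).
\]
The spaces of sections of the last two terms of the third sequence are the induced $\GL_4$-modules of highest weights $(p,0,0,0)$ and $(p-1,1,0,0)$. Their dimensions are $\binom{p+3}3$ and $4\binom{p+2}3-\binom{p+3}3$. The $p$-th powers of the coordinates show that $h^0(\varphi^*\mathcal S)\ge4$. Therefore
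\[
h^1(\varphi^*\mathcal S)\ \ge\ 4+4\binom{p+2}3-2\binom{p+3}3\ =\ 4+\frac{(p+1)(p+2)(p-3)}3,
\]
which is positive for $p\ge3$.
\end{proof}

\begin{theorem}
Let $p$ be odd. The local ring $R$ of the canonical model $X(2,1,0,0)'$ at the generic point of its closed orbit has dimension $4$ and depth $2$. In particular this model is not Cohen--Macaulay, and Conjecture III of \cite[Appendix B]{Z} is false.
\end{theorem}

\begin{proof}
Put $\widetilde X_R=\widetilde X\times_{X'}\Spec R$. Its reduced closed fiber is the Cartier divisor $D_\kappa$. Since $\mathcal N$ is ample, so is $\OO(-D_\kappa)$. Hence $H^2(\widetilde X_R,\OO(-jD_\kappa))=0$ for large $j$. By Lemma \ref{L:coh} and descending induction this holds for all $j\ge1$. So $H^1(\widetilde X_R,\OO)$ surjects onto $H^1(D_\kappa,\OO)$ and is nonzero.

Since $D_\kappa$ is integral and $\mathcal N$ is ample, $H^0(D_\kappa,\mathcal N^{-j})=0$ for $j\ge1$. It follows that $H^1(\widetilde X_R,\OO)$ injects into
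\[
\varinjlim_jH^1(\widetilde X_R,\OO(jD_\kappa))=H^1(\widetilde X_R\setminus D_\kappa,\OO)=H^2_\fm(R).
\]
Thus $H^2_\fm(R)\neq0$. The ring $R$ is normal of dimension $7-3$, so its depth is exactly $2$.
\end{proof}

By the Main Theorem, a power of Frobenius annihilates this module $H^2_\fm(R)$.

\begin{remark}
The complete intersection assertion of \cite{HS} also cannot be transferred to the canonical model. For $\Lat^2_1(K)=X(2,0)$, the construction of Lemma \ref{L:res} gives the ruled surface attached to an extension of $\OO(-p)$ by $\OO(p)$ on $\pr^1$. The canonical model is obtained by contracting a smooth rational curve of self-intersection $-2p$, so it is not even Gorenstein.
\end{remark}

\end{document}
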